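# Exponential relaxation of the Vlasov–Poisson–Fokker–Planck system for large data

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the free energy of the confined, repulsive Vlasov–Poisson–Fokker–Planck system decays exponentially, with no smallness assumption on the initial datum or on the charge. The rate does not depend on the solution, and its order in the friction is optimal. The confining potential need not be convex. In dimensions two and three the result holds for every bounded weak solution of finite energy. In every dimension $d\ge2$ it holds for weak solutions that satisfy the free energy inequality. The main new ingredient is a geometric inequality: the work of the Coulomb force along a Brenier map controls the concentration of charge at small scales.

## 1. Introduction

Let $d\ge2$, and let the charge $q>0$ and the friction $\gamma>0$ be arbitrary. We study
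$$
\partial_tf+v\cdot\nabla_xf+(K*\rho-\nabla V)\cdot\nabla_vf=\gamma\operatorname{div}_v(\nabla_vf+vf),\qquad \rho=\int f\,dv, \tag{1.1}
$$
for probability densities $f_t$ on $\mathbb R^d\times\mathbb R^d$. Here
$$
K(z)=\frac{q}{|\mathbb S^{d-1}|}\frac{z}{|z|^d}=-\nabla g(z)
$$
is the Coulomb force, and $g$ is a positive multiple of $|z|^{2-d}$, or of $-\log|z|$ if $d=2$. We write $H(\cdot|\cdot)$ for relative entropy and $\operatorname{Ent}(\rho)=\int\rho\log\rho$. Throughout we assume:

**(V)** $V\in C^2(\mathbb R^d)$ and $V\ge1$. For some $\Lambda$, $|\nabla V|\le\Lambda V$ and $\nabla^2V\ge-\Lambda\,\mathrm{Id}$. The probability measure proportional to $e^{-V}$ satisfies a logarithmic Sobolev inequality.

Harmonic traps and the double well $1+(|x|^2-1)^2$ are examples.

The equilibrium is $f_\infty=\pi(x)M(v)$, where $M$ is the standard Gaussian and $\pi$ is the probability density with $\pi\propto e^{-V-g*\pi}$. The relative free energy and its dissipation are
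$$
\mathcal F(f)=H(f|f_\infty)+\frac1{2q}\|K*(\rho-\pi)\|_{2}^2,\qquad I(f)=\iint\frac{|\nabla_vf+vf|^2}{f}.
$$

### 1.1 Results

By a *solution* we mean a narrowly continuous curve of probability densities that satisfies (1.1) in distributions. It is a *bounded finite-energy solution* if $\|f_t\|_\infty+\iint(|v|^2+V)f_t$ is bounded on bounded time intervals.

**Theorem 1.** *Let $d\in\{2,3\}$. There is $c=c(d,q,V)>0$ such that the following holds for every $\gamma>0$. Each bounded probability density $f_0$ with $\iint(|v|^2+V)f_0<\infty$ is the initial datum of a global bounded finite-energy solution, and every such solution satisfies*
$$
\mathcal F(f_t)\le 2\,e^{-c\min(\gamma,\,1/\gamma)\,t}\,\mathcal F(f_0)\qquad\text{for all }t\ge0. \tag{1.2}
$$

In particular $f_t\to f_\infty$ in $L^1$ and the electric field converges in $L^2$, both exponentially fast.

For general $d$, a *weak solution* on $[0,t_*)$ is a solution for which $\mathcal F(f_t)$ is locally bounded on $[0,t_*)$ and the force is absolutely integrable:
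$$
t\mapsto\iint|K(x-y)|\rho_t(x)\rho_t(y)\,dx\,dy\quad\text{belongs to }L^1_{\rm loc}(0,t_*). \tag{1.3}
$$

**Theorem 2.** *Let $d\ge2$. Estimate (1.2), with $c=c(d,q,V)>0$, holds on $[0,t_*)$ for every weak solution such that*
$$
\mathcal F(f_t)+\gamma\int_s^tI(f_r)\,dr\le\mathcal F(f_s) \tag{1.4}
$$
*for $s=0$ and almost every $s>0$, and all $t\in[s,t_*)$.*

Both theorems follow from a nonlinear space-time entropy inequality. Let $h(f)=H(f|\rho M)$. The Gaussian logarithmic Sobolev inequality gives $2h\le I$. Fix once and for all $0\le\theta\in C_c^\infty(0,1)$ with $\int\theta=1$.

**Theorem 3.** *Let $d\ge2$. There is $C_*=C_*(d,q,V)\ge1$ such that, for every $\gamma>0$ and every weak solution with $t_*>1$,*
$$
\int_0^1\theta(t)\,\mathcal F(f_t)\,dt\le C_*(1+\gamma)^2\int_0^1h(f_t)\,dt .
$$

The order $\min(\gamma,1/\gamma)$ cannot be improved under (V). For $V=1+|x|^2/2$, the translate $f_\infty(x-y(t),v-\dot y(t))$ solves (1.1) whenever $\ddot y+\gamma\dot y+y=0$, and its relative free energy is $(|y|^2+|\dot y|^2)/2$.

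One step of the proof uses compactness, so the constant $c$ is not explicit. We make no existence claim for $d\ge4$.

### 1.2 Previous results

Villani [V] calls convergence to equilibrium for (1.1) "one of the final goals" of hypocoercivity. He treats a smooth, weak interaction on the torus. The best previous results we know of are the following.

* **Large data, no rate.** Bouchut and Dolbeault [BD] proved convergence to equilibrium without a rate. See also [D2].
* **Weak coupling.** Hérau and Thomann [HT] proved exponential convergence for $d=2,3$ when the nonlinearity is small. Herda and Rodrigues [HR] also work in a weakly nonlinear regime.
* **Near equilibrium.** Exponential stability was proved by Hwang and Jang [HJ], Toshpulatov [T], and Gervais and Herda [GH]. The last paper allows any charge in $d=3$, for data close to $f_\infty$ in $H^s_xL^2_v(f_\infty^{-1})$.
* **Linearized or one-dimensional.** Addala, Dolbeault, Li and Tayeb [ADLT] treat the linearized system, and the nonlinear system for $d=1$, without a small mass assumption.
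* **Other interactions.** Global rates are known for regular interactions under smallness or convexity assumptions [BGM, CLRW]. Monmarché [Mo], building on Lu [Lu], obtained them for displacement convex energies. The Coulomb energy in $d\ge2$ is neither regular nor displacement semiconvex.

Theorem 1 removes the weak coupling and near-equilibrium restrictions together, for the true Coulomb force. It requires no regularity and no Gaussian tails of the data. Within their regimes, some of the perturbative results give stronger norms and allow weaker confinement than (V).

Our starting point was the paper of Adams, Duong and dos Reis [ADR], which treats a regularized version of (1.1) by a variational splitting scheme. They ask whether such methods can reach singular kernels, and whether the variational structure yields exponential convergence. We address both questions for the evolution equation itself. We do not study their discrete scheme.

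### 1.3 Method

Following Lu [Lu] and Li and Lu [LL], we differentiate $W_2^2(\rho_t,\sigma)$ twice in time, for a fixed density $\sigma$. A related computation for damped Euler equations appears in [CCT], and the use of space-time inequalities goes back to [AAMN]. The Coulomb force then appears paired with the Brenier map from $\rho_t$ to $\sigma$.

This pairing is nonnegative. A related positivity of repulsive forces was used by Serre [S]. In Section 3 we prove that the pairing is *coercive*: it controls an interaction energy more singular than the Coulomb energy. The short-range part of the force can therefore be absorbed, however large $q$ is.

In Section 4 we construct $\sigma$ by one minimizing movement step [JKO], which removes any need for convexity of $V$. What remains is a compact long-range term. We eliminate it by a compactness–uniqueness argument in the spirit of [G], using a rigidity theorem for finite-energy stationary states (Section 6).

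Unless stated otherwise, constants $c,C$ depend only on $d,q,V$.

## 2. Preliminaries

### 2.1 The equilibrium

The logarithmic Sobolev inequality gives $\int e^{c|x|^2-V}<\infty$. Since $\log V$ is Lipschitz, the values of $V$ on any unit ball are comparable. It follows that $V\ge c(1+|x|^2)$.

The density $\pi$ is classically obtained by minimizing $\operatorname{Ent}(\rho)+\int V\rho+\frac12\iint g(x-y)\rho(x)\rho(y)$; see [D1, D2]. We recall that
$$
\iint g(x-y)b(x)b(y)=q^{-1}\|K*b\|_2^2\ge0 \tag{2.1}
$$
when $b\in L^1\cap L^2$ has zero integral and finite second moment.

Any probability density $\rho\propto e^{-V-g*\rho}$ with finite second moment satisfies $\rho\le Ce^{-V/2}$, because $g*\rho\ge-C\log(2+|x|)$. Such a density equals $\pi$. To see this, integrate the constant function $\log(\rho/\pi)+g*(\rho-\pi)$ against $\rho-\pi$ and use (2.1).

The bound on $\pi$ shows that $K*\pi$ is bounded. Hence $\nabla\pi=\pi(K*\pi-\nabla V)\in L^1\cap L^\infty$, and $\nabla(K*\pi)$ is bounded and continuous. Thus $U=-\log\pi$ is $C^2$ and, for some $\Lambda_1\geq 0$,
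$$
\nabla U=\nabla V-K*\pi,\qquad \tfrac12V-C\le U\le CV,\qquad|\nabla U|\le CV,\qquad\nabla^2U\ge-\Lambda_1\mathrm{Id}. \tag{2.2}
$$
Logarithmic Sobolev inequalities are stable under Lipschitz perturbations of the potential [AS]. (For $d\ge3$ the perturbation $g*\pi$ is bounded, and the Holley–Stroock lemma suffices.) They imply Talagrand's inequality [OV]. So for some $\lambda>0$,
$$
2\lambda H(\rho|\pi)\le\int\rho\Big|\nabla\log\frac\rho\pi\Big|^2,\qquad \lambda W_2^2(\rho,\pi)\le2H(\rho|\pi). \tag{2.3}
$$
The entropy inequality also gives $\int V\rho\le C(1+H(\rho|\pi))$ and $\iint|v|^2f\le C(1+H(f|f_\infty))$.

### 2.2 Velocity moments

Let $u(x)$ and $\Sigma(x)$ be the mean and covariance of $f(x,\cdot)/\rho(x)$. Put $j=\rho u$ and $\Pi=\int v\otimes v\,f\,dv=\rho(u\otimes u+\Sigma)$. We have $H(f|f_\infty)=h(f)+H(\rho|\pi)$. Since Gaussians maximize entropy at given covariance,
$$
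\int\rho\,\big(|u|^2+\operatorname{tr}\Sigma-d-\log\det\Sigma\big)\le2h(f). \tag{2.4}
$$
With $\varphi(s)=s-1-\log s$ one has $|s-1|\le C(\varphi(s)+\sqrt{\varphi(s)})$. Applying this to the eigenvalues of $\Sigma$, we obtain
$$
\int\rho|u|^2\le2h,\qquad\int|\Pi-\rho\,\mathrm{Id}|\le C(h+\sqrt h). \tag{2.5}
$$
For a weak solution, velocity cutoffs and dominated convergence give
$$
\partial_t\rho+\operatorname{div}j=0,\qquad\partial_tj+\operatorname{div}\Pi=F:=\rho(K*\rho-\nabla V)-\gamma j, \tag{2.6}
$$
with $F\in L^1_{\rm loc}(0,t_*;L^1(\mathbb R^d))$. For a vector field $\zeta$ define
$$
\mathcal A_\rho(\zeta)=\frac12\iint K(x-y)\cdot(\zeta(x)-\zeta(y))\,\rho(x)\rho(y)\,dx\,dy.
$$
This equals $\int\rho\,\zeta\cdot K*\rho$ when $\zeta$ is bounded and $\iint|K|\rho\rho<\infty$. For Lipschitz $\zeta$, the kernel is bounded by a constant times $|x-y|^{2-d}$.

### 2.3 Splitting the density and the force

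Given $\rho$ with $H:=H(\rho|\pi)<\infty$, write
$$
\mu=\rho\mathbf 1_{\{\rho>2\pi\}},\qquad\nu=\rho-\mu,\qquad a=\nu-\pi.
$$
Then $\rho-\pi=a+\mu$ and $|a|\le\pi$. We have $H=\int\pi\,\Phi(\rho/\pi)$ with $\Phi(s)=s\log s-s+1$. Since $\Phi(s)\ge c(s-1)^2$ on $[0,2]$ and $\Phi(s)\ge cs$ on $[2,\infty)$,
$$
\int a^2/\pi+\|\mu\|_1\le CH. \tag{2.7}
$$

Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. For $0<\ell\le1$ put $K_\ell=\chi(|z|/\ell)K$ and $K^\ell=K-K_\ell$. The kernel $K^\ell$ is bounded and Lipschitz, vanishes at infinity, and has $\nabla K^\ell\in L^2$. Set
$$
p=d-2+\frac1d,\qquad\alpha=\frac1{2d},
$$
$$
N_\ell(\rho)=\sup_{0<r\le4\ell}r^{-p}\iint_{|x-y|\le r}\mu(x)\mu(y),\qquad R_\ell(\rho)=\|K^\ell*(\rho-\pi)\|_\infty^2 .
$$
Summing over dyadic shells gives
$$
\iint_{|x-y|\le r}|x-y|^{2-d-\alpha}\mu(x)\mu(y)\le Cr^\alpha N_\ell\qquad(r\le4\ell). \tag{2.8}
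$$
Also $\|K_\ell\|_1\le C\ell$ and $(|K_\ell|*|K_\ell|)(z)\le C|z|^{2-d-\alpha}\mathbf 1_{|z|\le4\ell}$. Therefore, with $C$ independent of $\ell$,
$$
\|K_\ell*a\|_2^2\le C\ell^2H,\qquad\|K_\ell*a\|_\infty\le C\ell,\qquad\big\||K_\ell|*\mu\big\|_2^2\le C\ell^\alpha N_\ell. \tag{2.9}
$$

We also need three estimates whose constants may depend on $\ell$:
$$
\|K*(\rho-\pi)\|_2^2\le C_\ell(H+N_\ell), \tag{2.10}
$$
$$
\iint|x-y|^{2-d}\,|\rho-\pi|(x)\,|\rho-\pi|(y)\le C_\ell(H+N_\ell), \tag{2.11}
$$
$$
\iint_{|x-y|\le r}|x-y|^{2-d}\rho(x)\rho(y)\le C_\ell\, r^\alpha(1+N_\ell)\qquad(r\le4\ell). \tag{2.12}
$$
For (2.10), use (2.9), (2.3) and $\|K^\ell*(\rho-\pi)\|_2\le\|\nabla K^\ell\|_2W_2(\rho,\pi)$. For (2.11), use Pinsker's inequality on $\{|x-y|>\ell\}$. On the complement, $|\rho-\pi|\le|a|+\mu$ gives the bound $C(\|a\|_2^2+\|a\|_\infty\|\mu\|_1+N_\ell)$. Finally, (2.12) follows from (2.8) and $\nu\le2\pi\le C$.

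## 3. Coulomb repulsion along a Brenier map

Let $\mathcal S_B$ be the set of compactly supported probability densities of finite entropy whose orthogonal projection onto every hyperplane has density at most $B$. The Brenier map from a density $\rho$ to $\sigma\in\mathcal S_B$ has the form $T=\nabla\psi$, with $\psi$ convex and globally Lipschitz.

**Lemma 3.1.** *Let $\psi$ be convex and Lipschitz, $T=\nabla\psi$, and $0\le\mu\in L^1(\mathbb R^d)$. Suppose that $T_\#\mu\le\sigma$ for some $\sigma\in\mathcal S_B$. Put*
$$
A_\ell=\iint_{|x-y|\le\ell}\frac{(T(x)-T(y))\cdot(x-y)}{|x-y|^d}\,\mu(x)\mu(y)\,dx\,dy.
$$
*Then, for $0<r\le4\ell$,*
$$
\iint_{|x-y|\le r}\mu(x)\mu(y)\le C(d,B)\,r^{\,d-2+1/d}\,\big(A_\ell+\|\mu\|_1\big).
$$

The exponent exceeds the Coulomb exponent $d-2$, which is the gain we need. The difficulty is that $T(x)-T(y)$ may be almost orthogonal to $x-y$.

*Proof.* The integrand of $A_\ell$ is nonnegative. By monotone convergence we may assume that $\mu$ is bounded.

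**Step 1: choice of a scale.** For dyadic $r$ let $S(r)=\sum_Q\mu(Q)^2$, the sum running over dyadic cubes of side $r$. Since $S(r)\le\|\mu\|_\infty\|\mu\|_1r^d$ and $p<d$, the quantity $r^{-p}S(r)$ attains its maximum over dyadic $r\le\ell/\sqrt d$. Call a maximizing scale $r_0$.

Given $r\le4\ell$, use cubes of dyadic side between $r/(8\sqrt d)$ and $r/(4\sqrt d)$. Each lies within distance $r$ of boundedly many others, and $2\mu(Q)\mu(Q')\le\mu(Q)^2+\mu(Q')^2$. So it suffices to prove
$$
r_0^{-p}S(r_0)\le C(A_\ell+\|\mu\|_1). \tag{3.1}
$$

**Step 2: flat cubes contribute little.** Let $\delta<1$ be dyadic. Call a cube $Q$ of side $r_0$ *flat* if at least a quarter of its mass lies within distance $\delta r_0$ of some affine subspace of dimension $d-2$. Such a neighbourhood meets at most $C\delta^{2-d}$ subcubes of $Q$ of side $\delta r_0$. By Cauchy–Schwarz and the choice of $r_0$,
$$
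\sum_{Q\text{ flat}}\mu(Q)^2\le C\delta^{2-d}S(\delta r_0)\le C\delta^{1/d}S(r_0).
$$
Fix $\delta=\delta(d)$ so that the right side is at most $S(r_0)/2$.

**Step 3: a lower bound on the other cubes.** Let $Q$ be non-flat, with mass $m>0$. Let $Z$ have law $\mu\mathbf 1_Q/m$, and set
$$
\xi=Z-\mathbb EZ,\qquad\omega=T(Z)-\mathbb ET(Z),\qquad\kappa=\mathbb E[\xi\cdot\omega]\ge0.
$$
We claim that
$$
\kappa\ge c(d,B)\,r_0\,m^{1/(d-1)}. \tag{3.2}
$$

We have $\omega=\nabla\psi_0(\xi)$ for the convex function $\psi_0(x)=\psi(x+\mathbb EZ)-x\cdot\mathbb ET(Z)$. Hence $\kappa=\mathbb E\psi_0(\xi)+\mathbb E\psi_0^*(\omega)$. Since $\xi$ and $\omega$ are centred, averaging Young's inequality gives $\psi_0\ge-\mathbb E\psi_0^*(\omega)$ and $\psi_0^*\ge-\mathbb E\psi_0(\xi)$ everywhere. Together with Young's inequality itself, this yields
$$
(x\cdot y)_+\le\psi_0(x)+\psi_0^*(y)+\kappa\qquad\text{for all }x,y.
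$$
If $\xi'$ is a copy of $\xi$ independent of $\omega$, then
$$
\mathbb E|\xi'\cdot\omega|=2\,\mathbb E(\xi'\cdot\omega)_+\le4\kappa.
$$
So $\xi$ belongs to $G=\{x:\mathbb E|x\cdot\omega|\le8\kappa\}$ with probability at least $1/2$.

Because $Q$ is not flat, we can successively choose $x_1,\dots,x_{d-1}\in G$, each at distance more than $\delta r_0$ from the linear span of its predecessors. They span a hyperplane $P$, and $|x_1\wedge\dots\wedge x_{d-1}|\ge(\delta r_0)^{d-1}$.

By Markov's inequality, with probability at least $1/2$ we have $|x_i\cdot\omega|\le16d\kappa$ for all $i$. These inequalities confine the projection of $\omega$ onto $P$ to a set of $(d-1)$-volume at most $(32d\kappa/(\delta r_0))^{d-1}$. That projection has density at most $B/m$. Hence
$$
\frac12\le\frac Bm\Big(\frac{32d\kappa}{\delta r_0}\Big)^{d-1},
$$
which is (3.2).

**Step 4: summation.** We have $\iint_{Q\times Q}(T(x)-T(y))\cdot(x-y)\,\mu\mu=2m^2\kappa$, and $\operatorname{diam}Q=\sqrt d\,r_0\le\ell$. Therefore
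$$
A_\ell\ge c\sum_{Q\text{ non-flat}}\mu(Q)^{2+\frac1{d-1}}\,r_0^{1-d}.
$$
Since $p=(d-1)^2/d$,
$$
m^2r_0^{-p}=\Big(m^{2+\frac1{d-1}}r_0^{1-d}\Big)^{\frac{d-1}d}m^{\frac1d}\le m^{2+\frac1{d-1}}r_0^{1-d}+m.
$$
Summing over non-flat cubes and using Step 2 gives (3.1). ∎

The next proposition takes the place of displacement convexity.

**Proposition 3.2.** *For all $B,\varepsilon>0$ there are $\ell\in(0,1]$ and $c_1>0$ with the following property. Suppose $H(\rho|\pi)<\infty$, $\iint|K|\rho\rho<\infty$ and $\sigma\in\mathcal S_B$. Let $T$ be the Brenier map from $\rho$ to $\sigma$, and let $\eta=T-\mathrm{id}$. Then*
$$
\mathcal A_\rho(\eta)-\int\rho\,\eta\cdot K*\pi\ \ge\ c_1N_\ell(\rho)-W_2^2(\rho,\sigma)-\varepsilon H(\rho|\pi)-R_\ell(\rho).
$$

*Proof.* Write $W=W_2(\rho,\sigma)=\|\eta\|_{L^2(\rho)}$ and $H=H(\rho|\pi)$. Constants may depend on $B$ but not on $\ell$. The left side equals $J_1+J_2+J_3-J_4+J_5$, where
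$$
J_1=\int\rho\,\eta\cdot K^\ell*(\rho-\pi),\qquad J_2=\int\rho\,\eta\cdot K_\ell*a,\qquad J_3=\int\nu\,\eta\cdot K_\ell*\mu,
$$
$$
J_4=\frac12\iint K_\ell(x-y)\cdot(x-y)\,\mu\mu,\qquad J_5=\frac12\iint K_\ell(x-y)\cdot(T(x)-T(y))\,\mu\mu.
$$
Since $T$ is bounded and monotone, $0\le J_5<\infty$. Lemma 3.1 and (2.7) give $N_\ell\le C(J_5+H)$, so
$$
J_5\ge\ell^{\alpha/2}J_5\ge\ell^{\alpha/2}(N_\ell/C-H).
$$
Using $\rho\le2\pi+\mu$, $\nu\le2\pi$ and (2.7)–(2.9), we find
$$
|J_1|\le W\sqrt{R_\ell},\qquad|J_2|\le CW\ell\sqrt H,\qquad|J_3|\le CW\sqrt{\ell^\alpha N_\ell},\qquad J_4\le C\ell^\alpha N_\ell.
$$
The same bounds show that all the integrals converge absolutely. By Young's inequality the total is at least
$$
-W^2-R_\ell-(C\ell^2+\ell^{\alpha/2})H+(\ell^{\alpha/2}/C-C\ell^\alpha)N_\ell.
$$
Choose $\ell$ small. ∎

## 4. A comparison density

**Lemma 4.1.** *For every $A>0$ there are $c_0,B>0$ with the following property. If $H(\rho|\pi)\le X$ and $0<X<\infty$, then some $\sigma\in\mathcal S_B$ satisfies*
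$$
H(\sigma|\pi)+A\,W_2^2(\rho,\sigma)\le(1-c_0)X.
$$

*Proof.* **Step 1: one minimizing movement.** Let $\tau=1/(16A)$. Let $\sigma_0$ minimize $H(\cdot|\pi)+W_2^2(\rho,\cdot)/(2\tau)$; it exists by the direct method. Put $H_0=H(\sigma_0|\pi)$ and $w=W_2(\rho,\sigma_0)$. Comparison with $\rho$ gives $H_0+w^2/(2\tau)\le X$.

Varying $\sigma_0$ along the flow of a field $\zeta\in C_c^\infty$, as in [JKO], gives
$$
\Big|\int(\operatorname{div}\zeta-\nabla U\cdot\zeta)\,\sigma_0\Big|\le\frac w\tau\|\zeta\|_{L^2(\sigma_0)}.
$$
So the Fisher information of $\sigma_0$ relative to $\pi$ is at most $w^2/\tau^2$, and (2.3) gives $w^2\ge2\lambda\tau^2H_0$. Hence $(1+\lambda\tau/2)H_0+4Aw^2\le X$. For some $c_0=c_0(A,\lambda)>0$ it follows that
$$
H_0+2Aw^2\le(1-3c_0)X. \tag{4.1}
$$

**Step 2: smoothing the peaks.** By (2.2) we can fix $L$ so that $\vartheta=L\sqrt\pi$ satisfies $\log(\vartheta/\pi)\ge V/4$. Write $\sigma_0=\sigma_\flat+m$ with $\sigma_\flat=\min(\sigma_0,\vartheta)$. For functions $n\ge0$ define the convex functional
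$$
J(n)=\int_{\mathbb R^d}\int_0^{n(x)}\log\frac{\vartheta(x)+s}{\pi(x)}\,ds\,dx\ \ge\ \frac14\int Vn.
$$
Since $\Phi'=\log$ and $\sigma_\flat\le\vartheta$,
$$
\int\pi\,\Phi\Big(\frac{\sigma_\flat+n}\pi\Big)\le\int\pi\,\Phi\Big(\frac{\sigma_\flat}\pi\Big)+J(n),
$$
with equality for $n=m$. In particular $J(m)\le H_0$.

The integrand of $J$ is $\log(Le^{U/2}+se^U)$, which is $1$-Lipschitz as a function of $U$. For $|z|\le r\le1$ we have $|U(x+z)-U(x)|\le CrV(x)$. Hence $J(m(\cdot-z))\le(1+Cr)J(m)$.

Let $m_r$ be the average of $m(\cdot-z)$ over $|z|\le r$, and let $\sigma_1=\sigma_\flat+m_r$. Then
$$
H(\sigma_1|\pi)\le(1+Cr)H_0,\qquad W_2^2(\sigma_0,\sigma_1)\le r^2\|m\|_1\le4r^2H_0.
$$
By (4.1), a small $r$ independent of $\rho$ and $X$ gives
$$
H(\sigma_1|\pi)+AW_2^2(\rho,\sigma_1)\le(1-2c_0)X.
$$
Since $\vartheta\le Ce^{-c|x|^2}$, the hyperplane marginals of $\sigma_1$ are bounded by $C+Cr^{1-d}=:B/2$.

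Finally, restrict $\sigma_1$ to a large ball and normalize. As the radius grows, the relative entropy and the distance to $\rho$ converge to those of $\sigma_1$. Since $X>0$, a large enough ball gives the required $\sigma$. ∎

## 5. The second derivative of the Wasserstein distance

The following is a version of the kinetic evolution variational inequality of Li and Lu [LL, Theorem 1.2]. We prove it because our force is singular and our solutions are weak.

**Lemma 5.1.** *Let $f$ be a weak solution with $t_*>1$, and let $\sigma\in\mathcal S_B$. Let $T_t$ be the Brenier map from $\rho_t$ to $\sigma$, and let $\eta_t=T_t-\mathrm{id}$. Then*
$$
\begin{aligned}
&\int\theta\Big[\operatorname{Ent}(\rho_t)-\operatorname{Ent}(\sigma)+\mathcal A_{\rho_t}(\eta_t)-\int\rho_t\nabla V\cdot\eta_t\Big]dt\\
&\qquad\le\int\theta\Big[2h(f_t)+\gamma\int j_t\cdot\eta_t\Big]dt-\frac12\int\theta''\,W_2^2(\rho_t,\sigma)\,dt.
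\end{aligned} \tag{5.1}
$$

*Proof.* Let $\Gamma(\rho)$ be the maximum of $\int x\cdot y$ over couplings of $\rho$ and $\sigma$. Then
$$
\tfrac12W_2^2(\rho,\sigma)=\tfrac12\int|x|^2\rho-\Gamma(\rho)+\text{const}.
$$
Since $\sigma$ has compact support, $\Gamma$ is Lipschitz for $W_1$. We shall prove
$$
\frac12\int\theta''\!\int|x|^2\rho_t\,dx\,dt=\int\theta\Big[\int\operatorname{tr}\Pi_t+\mathcal A_{\rho_t}(\mathrm{id})-\int(\rho_t\nabla V+\gamma j_t)\cdot x\Big]dt \tag{5.2}
$$
and
$$
\int\theta''\,\Gamma(\rho_t)\,dt\ge\int\theta\Big[\int F_t\cdot T_t+\int\operatorname{tr}\Pi_t-2h(f_t)+\operatorname{Ent}(\rho_t)-\operatorname{Ent}(\sigma)\Big]dt. \tag{5.3}
$$
Subtracting gives (5.1).

**Step 1: the virial identity.** Test (2.6) with the gradient fields $x\chi(|x|/R)$, which are uniformly Lipschitz, and let $R\to\infty$. Dominated convergence applies to every term except the one containing $V$. Since $x\cdot\nabla V\ge-C(1+|x|^2)$, monotone convergence handles that term and shows that it is finite. This proves (5.2).

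**Step 2: mollification.** Convolve $f$ in $t$ with a compactly supported mollifier of width $\epsilon$. Convolve it in $x$ with the probability kernel $k_\epsilon\propto\exp(-\sqrt{1+|x/\epsilon|^2})$. We work on a time interval slightly larger than the convex hull of $\operatorname{supp}\theta$.

The mollified quantities $\rho^\epsilon>0$, $j^\epsilon$, $\Pi^\epsilon$, $F^\epsilon$ are smooth and satisfy the two balance laws in (2.6). Put $u^\epsilon=j^\epsilon/\rho^\epsilon$ and $P^\epsilon=\Pi^\epsilon-\rho^\epsilon u^\epsilon\otimes u^\epsilon=\rho^\epsilon\Sigma^\epsilon$. From $|\nabla k_\epsilon|\le k_\epsilon/\epsilon$ and Cauchy–Schwarz,
$$
|P^\epsilon|+|\nabla P^\epsilon|\le C_\epsilon\operatorname{tr}\Pi^\epsilon\in L^1_x.
$$
Moreover $\rho^\epsilon(\partial_tu^\epsilon+u^\epsilon\cdot\nabla u^\epsilon)=F^\epsilon-\operatorname{div}P^\epsilon$.

The field $u^\epsilon$ is smooth and integrable against $\rho^\epsilon$. By [AGS, Proposition 8.1.8] there is a random trajectory with $\dot Z_t=u_t^\epsilon(Z_t)$ and $Z_t\sim\rho_t^\epsilon$. Its acceleration is integrable in time and probability.

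Let $T_t^\epsilon=\nabla\psi_t^\epsilon$ be the Brenier map from $\rho_t^\epsilon$ to $\sigma$. These maps are uniformly bounded. We have $\Gamma(\rho^\epsilon_{t+s})\ge\mathbb E[Z_{t+s}\cdot T_t^\epsilon(Z_t)]$, with equality at $s=0$. Hence
$$
\Gamma(\rho_{t+s}^\epsilon)+\Gamma(\rho_{t-s}^\epsilon)-2\Gamma(\rho_t^\epsilon)\ge\int_{-s}^s(s-|r|)\,\mathbb E\big[\ddot Z_{t+r}\cdot T_t^\epsilon(Z_t)\big]dr.
$$
Multiply by $\theta(t)/s^2$, integrate in $t$, and let $s\to0$. Continuity of translations in $L^1$ gives
$$
\int\theta''\,\Gamma(\rho_t^\epsilon)\,dt\ge\int\theta\int(F^\epsilon-\operatorname{div}P^\epsilon)\cdot T^\epsilon\,dx\,dt.
$$

**Step 3: the pressure.** The distributional Hessian of $\psi^\epsilon$ dominates its absolutely continuous part $\nabla^2\psi^\epsilon$, and $P^\epsilon\ge0$. Integrate by parts with cutoffs, and use $\operatorname{tr}(S_1S_2)\ge d+\log\det S_1+\log\det S_2$ for positive matrices. This gives
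$$
-\int\operatorname{div}P^\epsilon\cdot T^\epsilon\ge\int\rho^\epsilon\operatorname{tr}(\Sigma^\epsilon\nabla^2\psi^\epsilon)\ge\int\rho^\epsilon\big(d+\log\det\Sigma^\epsilon+\log\det\nabla^2\psi^\epsilon\big).
$$
The Monge–Ampère equation $\rho^\epsilon=\sigma(T^\epsilon)\det\nabla^2\psi^\epsilon$ holds almost everywhere [Mc]. With (2.4), the last integral is therefore at least
$$
\int\operatorname{tr}\Pi^\epsilon-2h(f^\epsilon)+\operatorname{Ent}(\rho^\epsilon)-\operatorname{Ent}(\sigma).
$$
This proves (5.3) for the mollified quantities.

**Step 4: the limit $\epsilon\to0$.** For each $t$, $\rho_t^\epsilon\to\rho_t$ narrowly, with bounded second moments. So $\Gamma(\rho^\epsilon_t)$ converges, and the entropy term is handled by lower semicontinuity and Fatou's lemma. The term $\int\operatorname{tr}\Pi^\epsilon$ is the time mollification of $\int\operatorname{tr}\Pi$. Since $h$ is convex and invariant under translations in $x$, $h(f^\epsilon_t)$ is at most the time mollification of $h(f_t)$.

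For the force term, $F^\epsilon\to F$ in $L^1$. For fixed $t$, the normalized potentials $\psi_t^\epsilon$ are convex and uniformly Lipschitz. Every subsequential limit is a Brenier potential from $\rho_t$ to $\sigma$, and along that subsequence the gradients converge almost everywhere. The Brenier map is unique $\rho_t$-a.e., and $F_t$ vanishes where $\rho_t$ does. Hence $\int F_t\cdot T_t^\epsilon\to\int F_t\cdot T_t$ for almost every $t$. Dominated convergence in $t$ completes the proof. ∎

## 6. Rigidity of stationary states

Define
$$
\mathcal G(\rho,\zeta)=\int\rho\,(\operatorname{div}\zeta-\nabla V\cdot\zeta)+\mathcal A_\rho(\zeta).
$$

**Proposition 6.1.** *Let $\rho$ be a probability density with $\int V\rho<\infty$ and $\iint|x-y|^{2-d}\rho\rho<\infty$. If $\mathcal G(\rho,\zeta)=0$ for all $\zeta\in C_c^\infty(\mathbb R^d;\mathbb R^d)$, then $\rho=\pi$.*

The product $\rho\,K*\rho$ is not assumed to be locally integrable.

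*Proof.* It suffices to show that $|K|*\rho$ is locally bounded. The equation then reads $\nabla\rho=-\rho\nabla(V+g*\rho)$, with $g*\rho$ locally Lipschitz. So $\rho\propto e^{-V-g*\rho}$, and $\rho=\pi$ by Section 2.1.

By dominated convergence, the equation extends to smooth bounded fields with bounded gradient. We use the multipliers familiar from Morawetz estimates and monotonicity formulas:
$$
\zeta(x)=(x-b)w(x),\qquad w(x)=(\epsilon^2+|x-b|^2)^{-\beta/2},
$$
where $b\in\mathbb R^d$ and $\max(1,d-2)\le\beta\le d-1$. With $n=(x-b)/|x-b|$ and $s=|x-b|^2/(\epsilon^2+|x-b|^2)$,
$$
\nabla\zeta=w(\mathrm{Id}-\beta s\,n\otimes n),\qquad\operatorname{div}\zeta=(d-\beta s)w\ge w.
$$

If $d=2$, then $\beta=1$ and $\zeta$ is monotone, so $\mathcal A_\rho(\zeta)\ge0$. Hence $\int\rho w\le\int\rho|\nabla V|$, and letting $\epsilon\to0$ proves the claim.

Let $d\ge3$. Since $|K|*|K|=C|z|^{2-d}$, we have $|K|*\rho\in L^2$. With $E=K*\rho$,
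$$
q\,\mathcal A_\rho(\zeta)=\int\Big(\tfrac12|E|^2\operatorname{div}\zeta-E\otimes E:\nabla\zeta\Big)\ge-\frac{\beta-d+2}2\int|E|^2w.
$$
For bounded, compactly supported $\rho$, the identity follows by integration by parts from $\operatorname{div}E=q\rho$ and $\operatorname{curl}E=0$. The general case follows by truncation and dominated convergence.

Let $b$ range over a compact set. Below, $C'$ denotes finite constants that are uniform in $\epsilon$ and in such $b$. Splitting into a small ball around $b$ and its complement gives $\int\rho|\nabla V||\zeta|\le\frac12\int\rho w+C'$. Therefore
$$
\int\rho w\le\frac{\beta-d+2}q\int|E|^2w+C'. \tag{6.1}
$$

For a ball $\Omega$ put $p_\Omega=\sup_{y\in\Omega}\int_\Omega|y-z|^{2-d}\rho(z)\,dz$. We claim that
$$
\int|K*(\rho\mathbf 1_\Omega)|^2w\le C\,p_\Omega\int\rho w, \tag{6.2}
$$
with $C=C(d,q)$. Expand the square as an integral over $y,z\in\Omega$. By symmetry we may restrict to $|x-y|\le|x-z|$. There
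$$
|x-y|^{1-d}|x-z|^{1-d}\le|x-y|^{1-d}\max\big(|x-y|,\tfrac12|y-z|\big)^{1-d}.
$$
The right side is a radially decreasing function of $x-y$, with integral $C|y-z|^{2-d}$.

The average of $w$ over any ball centred at $y$ is at most $Cw(y)$. Indeed, for radii $r\le(\epsilon+|y-b|)/2$ the values of $w$ on the ball are comparable, and for larger radii the average is at most $Cr^{-\beta}$. So the integral in $x$ is at most $C|y-z|^{2-d}w(y)$, which proves (6.2).

Now take $\Omega=\{|x-x_0|<2r\}$ and $|b-x_0|\le r$. The field $K*(\rho\mathbf 1_{\Omega^c})$ is in $L^2$ and is bounded on $\{|x-x_0|\le3r/2\}$. Hence (6.1) and (6.2) give
$$
\int\rho w\le C_0(\beta-d+2)\,p_\Omega\int\rho w+C', \tag{6.3}
$$
with $C_0=C_0(d,q)$. We now use three values of $\beta$, letting $\epsilon\to0$ each time.

1. With $\beta=d-2$, (6.1) shows that $p_\Omega<\infty$ for every ball.
2. Take $r=1$ and $\beta=d-2+\delta$, with $\delta>0$ so small that $C_0\delta p_\Omega\le1/2$. Then (6.3) bounds $\int\rho|x-b|^{2-d-\delta}$ uniformly for $|b-x_0|\le1$. Consequently $p_\Omega=O(r^\delta)$ as $r\to0$.
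3. Take $\beta=d-1$ and $r$ so small that $C_0p_\Omega\le1/2$. Then (6.3) bounds $|K|*\rho$ near $x_0$.

Since $x_0$ is arbitrary, the proof is complete. ∎

## 7. Proofs of Theorems 3 and 2

### Proof of Theorem 3

Apply Lemma 4.1 with $A=\Lambda_1+4$ to obtain $c_0$ and $B$. Then apply Proposition 3.2 with this $B$ and $\varepsilon=c_0/2$ to obtain $\ell$ and $c_1$. These constants depend only on $d,q,V$. For a weak solution put
$$
D=(1+\gamma)^2\int_0^1h(f_t)\,dt,\quad X=\int\theta H(\rho_t|\pi)\,dt,\quad Y=\int\theta N_\ell(\rho_t)\,dt,\quad\bar\rho=\int\theta\rho_t\,dt.
$$
By (2.10), it suffices to prove $X+Y\le CD$. If $X=0$ then $Y=0$, so we assume $X>0$.

**Step 1: coercivity up to a compact term.** The continuity equation and (2.5) give $W_2^2(\rho_s,\rho_t)\le2D$ for $s,t\in[0,1]$; see [AGS, Theorem 8.3.1]. By convexity,
$$
W_2^2(\rho_t,\bar\rho)\le2D,\qquad H(\bar\rho|\pi)\le X. \tag{7.1}
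$$
Let $\sigma$ be given by Lemma 4.1 for $\bar\rho$ and $X$. Put $\mathsf W=\sup_{t\in[0,1]}W_2(\rho_t,\sigma)$, so that $\mathsf W^2\le2W_2^2(\bar\rho,\sigma)+4D$.

The oscillation of $W_2^2(\rho_t,\sigma)$ on $[0,1]$ is at most $2\mathsf W\sqrt{2D}$, and $\int\theta''=0$. Together with (2.5), this bounds the right side of (5.1) by
$$
CD+C\mathsf W\sqrt D\le\mathsf W^2+CD.
$$
On the left side of (5.1), write $\nabla V=\nabla U+K*\pi$. By (2.2),
$$
-\int\rho_t\nabla U\cdot\eta_t\ge\int U\rho_t-\int U\sigma-\frac{\Lambda_1}2\mathsf W^2.
$$
Proposition 3.2 applies for almost every $t$, and we obtain
$$
\Big(1-\frac{c_0}2\Big)X+c_1Y\le H(\sigma|\pi)+\Big(\frac{\Lambda_1}2+2\Big)\mathsf W^2+\int\theta R_\ell(\rho_t)\,dt+CD.
$$
By the choice of $\sigma$, the first two terms on the right add up to at most $(1-c_0)X+CD$. Since $K^\ell$ is Lipschitz, (7.1) gives $R_\ell(\rho_t)\le2R_\ell(\bar\rho)+CD$. Hence
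$$
X+Y\le C\big(R_\ell(\bar\rho)+D\big). \tag{7.2}
$$
By Pinsker's inequality we also have
$$
R_\ell(\bar\rho)\le C\|\bar\rho-\pi\|_1^2\le C\min(1,X). \tag{7.3}
$$
So it only remains to prove $X\le CD$.

**Step 2: approximate stationarity.** Test the momentum equation with $\theta(t)\zeta(x)$, where $\zeta\in C_c^\infty$:
$$
\int\theta\,\mathcal G(\rho_t,\zeta)\,dt=\int(\gamma\theta-\theta')\int j_t\cdot\zeta\,dx\,dt-\int\theta\int(\Pi_t-\rho_t\mathrm{Id}):\nabla\zeta\,dx\,dt.
$$
By (2.5), with $C_\zeta$ independent of $\gamma$,
$$
\Big|\int\theta\,\mathcal G(\rho_t,\zeta)\,dt\Big|\le C_\zeta(D+\sqrt D). \tag{7.4}
$$

Suppose that $X\le CD$ fails for every $C$. Then there are weak solutions $f^n$, with arbitrary frictions $\gamma_n$, such that $X_n>nD_n$. By (7.2) and (7.3), for large $n$,
$$
X_n+Y_n\le CR_\ell(\bar\rho_n)\le C\min(1,X_n). \tag{7.5}
$$
So $X_n$ is bounded and $D_n\to0$. After passing to a subsequence, $X_n\to X_*\in[0,\infty)$.

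**Step 3: the case $X_*>0$.** By (7.1), a subsequence of $\bar\rho_n$ converges narrowly to a density $\rho$ with $H(\rho|\pi)<\infty$, and $\rho_t^n\to\rho$ narrowly for every $t\in[0,1]$. By (2.12) and (7.5),
$$
\int\theta\iint_{|x-y|<r}|x-y|^{2-d}\rho_t^n(x)\rho_t^n(y)\,dx\,dy\,dt\le Cr^\alpha\qquad(r\le4\ell).
$$
By lower semicontinuity, $\rho$ satisfies the same bound.

The kernel defining $\mathcal A_\rho(\zeta)$ is bounded and continuous away from the diagonal. The last estimate makes the contribution near the diagonal uniformly small. We may therefore pass to the limit in (7.4) and get $\mathcal G(\rho,\zeta)=0$ for all $\zeta$.

Proposition 6.1 gives $\rho=\pi$. Since $K^\ell$ is bounded and Lipschitz, $R_\ell(\bar\rho_n)\to0$. This contradicts (7.5).

**Step 4: the case $X_*=0$.** Let $\bar a_n$ and $\bar\mu_n$ be the $\theta$-averages of the functions $a$ and $\mu$ associated with $\rho_t^n$. Then $\bar\rho_n-\pi=\bar a_n+\bar\mu_n$. By (2.7), along a subsequence,
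$$
\bar a_n/\sqrt{X_n}\rightharpoonup b\ \text{ in }L^2(\pi^{-1}),\qquad\bar\mu_n/\sqrt{X_n}\to0\ \text{ in }L^1.
$$
In particular $\int b=0$.

Since $\mathcal G(\pi,\zeta)=0$, we have the exact expansion
$$
\mathcal G(\rho,\zeta)=\int(\rho-\pi)\,\mathcal L\zeta+\mathcal A_{\rho-\pi}(\zeta),
$$
where $\mathcal L\zeta$ is the bounded function
$$
\mathcal L\zeta(x)=\operatorname{div}\zeta(x)-\nabla U(x)\cdot\zeta(x)-\int K(x-y)\cdot\zeta(y)\,\pi(y)\,dy.
$$
By (2.11) and (7.5), the $\theta$-average of the quadratic term is $O(X_n)$. Divide (7.4) by $\sqrt{X_n}$ and let $n\to\infty$. This gives $\int b\,\mathcal L\zeta=0$, that is,
$$
\int\frac b\pi\operatorname{div}(\pi\zeta)+\int(K*b)\cdot\pi\zeta=0.
$$
By density this holds for all $\zeta\in C_c^1$, so $b/\pi+g*b$ is constant. Integrating against $b$ and using (2.1) gives $\int b^2/\pi\le0$. Thus $b=0$.

The map $x\mapsto K^\ell(x-\cdot)$ is continuous into $L^2(\pi)$ and tends to zero at infinity, so its range is relatively compact. Weak convergence to zero therefore implies $\|K^\ell*\bar a_n\|_\infty=o(\sqrt{X_n})$. The same holds for $\bar\mu_n$, because $K^\ell$ is bounded. Hence $R_\ell(\bar\rho_n)=o(X_n)$, which again contradicts (7.5). ∎

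### Proof of Theorem 2

Call $s$ *good* if (1.4) holds from time $s$. Let $s$ be good and $s+1\le t<t_*$. Almost every $r\in(s,s+1)$ is good, and for such $r$ we have $\mathcal F(f_t)\le\mathcal F(f_r)$. Theorem 3 and $2h\le I$ give
$$
\mathcal F(f_t)\le\frac{C_*(1+\gamma)^2}2\int_s^{s+1}I(f_r)\,dr\le\frac{\mathcal F(f_s)-\mathcal F(f_t)}k,\qquad k=\frac{2\gamma}{C_*(1+\gamma)^2}\le\frac12.
$$
So $\mathcal F(f_t)\le\mathcal F(f_s)/(1+k)$. Iterating along good times $t_0=0$ and $t_{n+1}\in[t_n+1,t_n+2]$, we get
$$
\mathcal F(f_t)\le(1+k)^{-\lfloor t/2\rfloor}\mathcal F(f_0)\le2e^{-kt/4}\mathcal F(f_0).
$$
Finally, $k\ge\min(\gamma,1/\gamma)/(2C_*)$. ∎

## 8. Proof of Theorem 1

Let $d\in\{2,3\}$. We show that every bounded finite-energy solution satisfies the hypotheses of Theorem 2, and then that such solutions exist. We work on a finite interval $[0,t_1]$ and write $E=K*\rho$.

The usual interpolation between $\|f\|_\infty$ and the kinetic energy bounds $\rho_t$ in $L^1\cap L^{1+2/d}$. Since $1+2/d\ge2d/(d+1)$, the Hardy–Littlewood–Sobolev inequality gives (1.3). The entropy and the interaction energy are also bounded. By (2.1),
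$$
\mathcal F(f)=\operatorname{Ent}(f)+\iint\big(\tfrac12|v|^2+V\big)f+\frac12\iint g(x-y)\rho(x)\rho(y)+\text{const}. \tag{8.1}
$$
So $f$ is a weak solution. It remains to check (1.4).

**Step 1: the work of the field is integrable.** We claim that
$$
\int_0^{t_1}\!\!\int\rho\,(|K|*\rho)^2\,dx\,dt<\infty. \tag{8.2}
$$
For $d=2$ this holds because $\rho_t$ is bounded in $L^2$ and $|K|*\rho_t$ is bounded in $L^4$.

For $d=3$ we borrow an idea used by Z. Wang [W] for the Vlasov–Poisson system. Serre's compensated integrability theorem ([S]; see [W, Theorem 3.1]) states the following. If $\mathsf A\in L^1(\mathbb R^4)$ takes values in the positive semidefinite symmetric $4\times4$ matrices, and its row-wise divergence is a finite measure, then $(\det\mathsf A)^{1/3}\in L^1$. By (2.6) it applies to
$$
\mathsf A=\mathbf 1_{(0,t_1)}(t)\int(1,v)\otimes(1,v)\,f\,dv.
$$
On $(0,t_1)$ we have $\det\mathsf A=\rho^4\det\Sigma$. The conditional velocity density is bounded by $\|f\|_\infty/\rho$, so the Gaussian entropy bound gives $\det\Sigma\ge c\rho^2/\|f\|_\infty^2$. Hence $\rho\in L^2_{t,x}$. Now (8.2) follows from
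$$
\int\rho\,(|K|*\rho)^2\le\|\rho\|_{3/2}\big\||K|*\rho\big\|_6^2\le C\|\rho\|_{3/2}\|\rho\|_2^2.
$$
In both dimensions, Cauchy–Schwarz then shows that $|v|f\,(|K|*\rho)$ is integrable in $(t,x,v)$.

**Step 2: energy.** Let $0\le s\le t\le t_1$. Test (1.1) with smooth truncations of $\frac12|v|^2+V$. By Step 1 and dominated convergence,
$$
\Big[\iint\big(\tfrac12|v|^2+V\big)f\Big]_s^t=\int_s^t\!\!\int j\cdot E+\gamma\int_s^t\!\!\iint(d-|v|^2)f. \tag{8.3}
$$
Let $g_\epsilon$ be a radial mollification of $g$. Newton's theorem gives $|\nabla g_\epsilon|\le|K|$ and $g_\epsilon\uparrow g$. Differentiate $\iint g_\epsilon\rho\rho$ using the continuity equation, and let $\epsilon\to0$ using Step 1:
$$
\Big[\frac12\iint g(x-y)\rho(x)\rho(y)\Big]_s^t=-\int_s^t\!\!\int j\cdot E. \tag{8.4}
$$

**Step 3: entropy.** The phase-space field $\mathbf b=(v,E-\nabla V-\gamma v)$ has divergence $-\gamma d$. By the Calderón–Zygmund estimate it belongs to $L^1_tW^{1,1}_{\rm loc}$. Since $f$ is bounded, the commutator lemma [DL, Lemma II.1] shows that its mollifications in $(x,v)$ satisfy
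$$
\partial_tf_\epsilon+\operatorname{div}(\mathbf bf_\epsilon)-\gamma\Delta_vf_\epsilon\to0\quad\text{in }L^1(0,t_1;L^1_{\rm loc}).
$$
Let $\beta_\delta(z)=(z+\delta)\log(z+\delta)-\delta\log\delta$. Then $z\beta_\delta'(z)-\beta_\delta(z)\le z$ and $|\beta_\delta(f)|\le C_\delta f$.

Multiply by $\beta_\delta'(f_\epsilon)$ and by a cutoff at radius $R$, and integrate over $[s,t]\times\mathbb R^{2d}$. Let $\epsilon\to0$, using lower semicontinuity for the gradient term. Next let $R\to\infty$; the cutoff errors vanish because $(1+|\mathbf b|)f$ is integrable. Finally let $\delta\to0$, by monotone convergence. We obtain
$$
\operatorname{Ent}(f_t)+\gamma\int_s^t\!\!\iint\frac{|\nabla_vf|^2}f\le\operatorname{Ent}(f_s)+\gamma d\,(t-s). \tag{8.5}
$$
Since $I(f)=\iint|\nabla_vf|^2/f-2d+\iint|v|^2f$, adding (8.3)–(8.5) and using (8.1) gives (1.4) for all $s\le t$. Theorem 2 now yields (1.2).

**Step 4: existence.** This is the classical construction; compare [CS]. Replace $g$ by $g_{1/n}$, and put $K_n=-\nabla g_{1/n}$. Replace $V$ by smooth potentials $V_n$, each equal to $|x|^2$ outside a compact set, with $V_n\to V$ in $C^1_{\rm loc}$ and $c|x|^2\le V_n\le CV$.

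The corresponding McKean–Vlasov stochastic equation has Lipschitz coefficients, so it has a global solution with initial law $f_0$. By the maximum principle, its law $f_t^n$ satisfies $\|f_t^n\|_\infty\le e^{\gamma dt}\|f_0\|_\infty$. By Itô's formula, its total energy grows by at most $\gamma dt$. Since $-C(1+|z|)\le g_{1/n}(z)\le g(z)$, the quantity $\iint(|v|^2+V_n)f_t^n$ is bounded uniformly in $n$ on bounded time intervals.

The equation gives equicontinuity in time against test functions. So a subsequence converges, for every $t$, narrowly and weakly-$*$ in $L^\infty$ to a narrowly continuous curve $f_t$. Splitting the kernel at a small radius, and using $|K_n|\le|K|\in L^1_{\rm loc}$, shows that $K_n*\rho_t^n\to K*\rho_t$ in $L^1_{\rm loc}$, boundedly in $t$. We can therefore pass to the limit in the equation. By lower semicontinuity, $f$ is a global bounded finite-energy solution. ∎

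## References

[AAMN] D. Albritton, S. Armstrong, J.-C. Mourrat, M. Novack, *Variational methods for the kinetic Fokker–Planck equation*, Anal. PDE 17 (2024).

[ADLT] L. Addala, J. Dolbeault, X. Li, M. L. Tayeb, *$L^2$-hypocoercivity and large time asymptotics of the linearized Vlasov–Poisson–Fokker–Planck system*, J. Stat. Phys. 184 (2021).

[ADR] D. Adams, M. H. Duong, G. dos Reis, *Operator-splitting schemes for degenerate, non-local, conservative-dissipative systems*, arXiv preprint (2021).

[AGS] L. Ambrosio, N. Gigli, G. Savaré, *Gradient Flows in Metric Spaces and in the Space of Probability Measures*, 2nd ed., Birkhäuser, 2008.

[AS] S. Aida, I. Shigekawa, *Logarithmic Sobolev inequalities and spectral gaps: perturbation theory*, J. Funct. Anal. 126 (1994).

[BD] F. Bouchut, J. Dolbeault, *On long time asymptotics of the Vlasov–Fokker–Planck equation and of the Vlasov–Poisson–Fokker–Planck system with Coulombic and Newtonian potentials*, Differential Integral Equations 8 (1995).

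[BGM] F. Bolley, A. Guillin, F. Malrieu, *Trend to equilibrium and particle approximation for a weakly selfconsistent Vlasov–Fokker–Planck equation*, arXiv:0906.1417.

[CCT] J. A. Carrillo, Y.-P. Choi, O. Tse, *Convergence to equilibrium in Wasserstein distance for damped Euler equations with interaction forces*, Comm. Math. Phys. 365 (2019).

[CLRW] F. Chen, Y. Lin, Z. Ren, S. Wang, *Uniform-in-time propagation of chaos for kinetic mean field Langevin dynamics*, Electron. J. Probab. 29 (2024).

[CS] J. A. Carrillo, J. Soler, *On the initial value problem for the Vlasov–Poisson–Fokker–Planck system with initial data in $L^p$ spaces*, Math. Methods Appl. Sci. 18 (1995).

[D1] J. Dolbeault, *Stationary states in plasma physics: Maxwellian solutions of the Vlasov–Poisson system*, Math. Models Methods Appl. Sci. 1 (1991).

[D2] J. Dolbeault, *Free energy and solutions of the Vlasov–Poisson–Fokker–Planck system: external potential and confinement*, J. Math. Pures Appl. 78 (1999).

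[DL] R. J. DiPerna, P.-L. Lions, *Ordinary differential equations, transport theory and Sobolev spaces*, Invent. Math. 98 (1989).

[G] Y. Guo, *The Vlasov–Poisson–Boltzmann system near Maxwellians*, Comm. Pure Appl. Math. 55 (2002).

[GH] P. Gervais, M. Herda, *Well-posedness and long-time behavior for self-consistent Vlasov–Fokker–Planck equations with general potentials*, arXiv:2408.16468.

[HJ] H. J. Hwang, J. Jang, *On the Vlasov–Poisson–Fokker–Planck equation near Maxwellian*, Discrete Contin. Dyn. Syst. Ser. B 18 (2013).

[HR] M. Herda, L. M. Rodrigues, *Large-time behavior of solutions to Vlasov–Poisson–Fokker–Planck equations: from evanescent collisions to diffusive limit*, arXiv:1706.05880.

[HT] F. Hérau, L. Thomann, *On global existence and trend to the equilibrium for the Vlasov–Poisson–Fokker–Planck system with exterior confining potential*, arXiv:1505.01698.

[JKO] R. Jordan, D. Kinderlehrer, F. Otto, *The variational formulation of the Fokker–Planck equation*, SIAM J. Math. Anal. 29 (1998).

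[LL] B. Li, J. Lu, *Space-time HWI inequalities and the Wasserstein current for kinetic equations*, arXiv:2611.04831.

[Lu] J. Lu, *A sharp hypocoercive entropy decay estimate for underdamped Langevin dynamics*, arXiv:2605.01933.

[Mc] R. J. McCann, *A convexity principle for interacting gases*, Adv. Math. 128 (1997).

[Mo] P. Monmarché, *Nesterov acceleration for the Wasserstein minimization of displacement-convex free energies*, arXiv:2605.13186.

[OV] F. Otto, C. Villani, *Generalization of an inequality by Talagrand and links with the logarithmic Sobolev inequality*, J. Funct. Anal. 173 (2000).

[S] D. Serre, *Compensated integrability. Applications to the Vlasov–Poisson equation and other models of mathematical physics*, J. Math. Pures Appl. 127 (2019).

[T] G. Toshpulatov, *Well-posedness and trend to equilibrium for the Vlasov–Poisson–Fokker–Planck system with a confining potential*, arXiv:2310.12258.

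[V] C. Villani, *Hypocoercivity*, Mem. Amer. Math. Soc. 202 (2009); arXiv:math/0609050.

[W] Z. Wang, *A critical density estimate for the Vlasov–Poisson system: energy conservation and moment propagation*, arXiv:2607.26840.
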